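\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{setting}{Basic Setting}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\br}{\mathbf r}
\newcommand{\bmm}{\mathbf m}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

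\title{On convergence of random Lotka--Volterra dynamics\\ with correlated interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the Lotka--Volterra or replicator equation for $n$ species, with Gaussian interactions of variance $\sigma^2/n$ and correlation $\gamma$ between reciprocal entries. Opper--Diederich and Bunin predicted that the dynamics settles at a fixed point when $\sigma<\sqrt2/(1+\gamma)$ and fails to do so beyond this value. For every $\gamma\in[-1,1]$ and every $\sigma$ below the threshold, we prove that the trajectory from a given initial state converges as $t\to\infty$, with probability tending to one. The limit has truncated Gaussian abundances, and the time integral of the mean squared distance to it is bounded uniformly in $n$. For $|\gamma|<1$, we show that no such bound holds above the threshold. The proof adapts the cavity comparison of Chen and Tang. Its main step is to show that the Onsager memory created by the correlations fades.
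\end{abstract}

\section{Introduction}

Fix $\sigma>0$ and $\gamma\in[-1,1]$. For $n\ge1$, let $W$ be an $n\times n$ centered Gaussian matrix in which the pairs $(W_{ij},W_{ji})$, $i<j$, and the diagonal entries are independent, with
\[
\E W_{ij}^2=1,\qquad \E W_{ij}W_{ji}=\gamma\quad(i\ne j),\qquad \E W_{ii}^2=1+\gamma .
\]
Set $A=\sigma W/\sqrt n$ and $Q=I-A$. We use the inner product $\la v,w\ra=n^{-1}\sum_iv_iw_i$ and its norm $\|\cdot\|$. Products and functions of vectors are taken coordinatewise. Given a mean competition $\mu\in\R$, the Lotka--Volterra equation for the abundances $N(t)\in(0,\infty)^n$ is
\begin{equation}\label{LV}
\dot N=N\bigl(1-\mu\la1,N\ra-QN\bigr).
\end{equation}
Let $\bar N=\la1,N\ra$. In the time $\int\bar N\,dt$, the relative abundances $\bx=N/\bar N$ solve the replicator equation
\begin{equation}\label{rep}
\dot\bx=\bx\bigl(\la\bx,Q\bx\ra-Q\bx\bigr),\qquad\la1,\bx\ra=1,
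\end{equation}
and the mean abundance solves the linear equation
\begin{equation}\label{mass}
\dot{\bar N}=1-\bigl(\mu+\la\bx,Q\bx\ra\bigr)\bar N .
\end{equation}

These equations are the standard nonlinear setting for May's question \cite{May} of whether a large complex ecosystem is stable. Using dynamical mean-field theory and the cavity method, Opper and Diederich \cite{OD} for \eqref{rep}, and Bunin \cite{Bunin} and Galla \cite{Galla} for \eqref{LV}, predicted a transition at
\[
\sigma_c=\frac{\sqrt2}{1+\gamma}\qquad(\sigma_c=\infty\text{ if }\gamma=-1).
\]
Below $\sigma_c$, the relative abundances should converge to a fixed point with a truncated Gaussian distribution. Above it, one expects chaos or aging; see \cite{RBBC} for numerics and \cite{LR,RRBBT} for replica computations of the number of equilibria. The value $\sigma_c$ is found by assuming that the dynamics converges and forgets its past, and then testing the resulting solution for local stability, in the manner of de Almeida and Thouless.

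Rigorous proofs of convergence have relied on Volterra's Lyapunov function \cite{Tak}, which decreases when $Q+Q^T$ is positive definite. In this way Clenet, El Ferchichi and Najim \cite{CEN} obtained a globally stable equilibrium for $\mu=0$ and
\begin{equation}\label{old}
\sigma<\frac1{\sqrt{2(1+\gamma)}} .
\end{equation}
Under \eqref{old}, the law of this equilibrium was identified through approximate message passing (AMP) by Akjouj, Hachem, Ma\"ida and Najim \cite{AHMN} for $\gamma=1$, and by Gueddari, Hachem and Najim \cite{GHN} for all $\gamma$. These papers point out that the cavity equations remain solvable up to $\sigma_c$, and leave the gap open. The gap is nonempty for every $\gamma>-1$. In its interior, $Q+Q^T$ has a positive fraction of negative eigenvalues.

In this paper we prove convergence in the whole gap, and we show that $\sigma_c$ is sharp for $|\gamma|<1$. We start from an idea of Chen and Tang \cite{CT}. To prove that Bolthausen's iteration \cite{Bol} converges to the magnetization of the Sherrington--Kirkpatrick model, they passed both vectors through the same cavity recursion. The two cavity fields are then jointly Gaussian, so the overlap of the two vectors can be computed, and the de Almeida--Thouless condition forces them to agree. We let the trajectory of \eqref{rep} take the place of the magnetization. A new difficulty appears when $\gamma\neq0$. An AMP algorithm subtracts the Onsager term, whereas the dynamics keeps it, in the form of a memory of its entire past.

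\section{Main results}

\begin{setting}
The initial state $\bx(0)$ is deterministic, $\la1,\bx(0)\ra=1$, and its entries lie in a fixed compact subset of $(0,\infty)$. Its empirical law converges to that of a random variable $x_0$. ``With high probability'' (w.h.p.) means with probability tending to one as $n\to\infty$. We put $L=1+3\sigma$, so that $\|A\|,\|Q\|\le L$ w.h.p. We write $Z$ for a standard normal variable, $\varphi$ and $\Phi$ for its density and distribution function, and $r_\pm=\max(\pm r,0)$.
\end{setting}

We first place all cavity fields on one probability space.

\begin{definition}[Cavity space]
Let $\cF_0$ be generated by $x_0$, and put $H_{-1}=\{0\}$ and $H_k=L^2(\cF_k)$. Given $\cF_k$, adjoin an independent isonormal Gaussian process $S$ indexed by $H_k\ominus H_{k-1}$, and let $\cF_{k+1}$ be the enlarged $\sigma$-field. Let $H=L^2(\bigvee_k\cF_k)$, with inner product $\la v,w\ra=\E vw$. Then $S$ extends to a linear isometry of $H$ into itself, and $(Sv)_{v\in H}$ is a centered Gaussian process independent of $x_0$. If $v\perp H_k$, then $Sv$ is independent of $\cF_{k+1}$. Set
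\[
\cA=\sigma(S+\gamma S^*),\qquad\cQ=I-\cA .
\]
\end{definition}

The relation $\E(Sv)(Sw)=\E vw$ is the covariance structure of \cite[Theorem 1]{CT}, and $S^*$ is the Onsager term.

\begin{definition}[Programs]
A \emph{program} is a finite list that starts with $x_0$. Each later entry is either a Lipschitz function of earlier entries, or $\cA v$ for an earlier entry $v$, which is then called a \emph{query}. Entries of programs are called \emph{outputs}. Replacing $(x_0,\cA)$ by $(\bx(0),A)$ turns an output $v$ into a vector $\mathbf v\in\R^n$.
\end{definition}

\begin{definition}[Cavity iteration]
For $0<h\le1$ write $\underline t=h\lfloor t/h\rfloor$. Define $x(t),X(t)\in H$ by
\begin{equation}\label{scheme}
X(t)=\int_0^tx,\qquad x(t)=x_0\exp\bigl(\lambda(t)+\cA X(\underline t)-X(t)\bigr),
\end{equation}
where the number $\lambda(t)$ is such that $\E x(t)=1$. Explicitly, on each cell of the grid,
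\[
X(t)=\log\bigl(e^{X(\underline t)}+c(t)x_0e^{\cA X(\underline t)}\bigr),
\]
where $c(t)\ge0$ is determined by $\E X(t)=t$, and $e^\lambda=\dot c$. Thus $X(t)$ is an output, and so is $x(t)$ when $t\ne\underline t$.
\end{definition}

Our first result holds for all $\sigma$ and $\gamma$. It says that this iteration describes \eqref{rep} on bounded time intervals.

\begin{theorem}\label{thm1}
{\rm(i)} For outputs $v^1,\dots,v^k$, the joint empirical law of $\mathbf v^1,\dots,\mathbf v^k$ converges in probability, in the Wasserstein distance $W_2$, to the law of $(v^1,\dots,v^k)$.

{\rm(ii)} Let $T,\eps>0$. For every small enough $h$, there is a step function $y$ on $[0,T]$, whose values are outputs, such that $\int_0^T\|x-y\|^2\le\eps$ and, w.h.p., $\int_0^T\|\bx-\by\|^2\le\eps$.
\end{theorem}

Part (i) is a form of state evolution \cite{BM,Bol,GHN,Yang}, and the language of programs is Yang's \cite{Yang}. To describe the fixed point, let
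\[
F(r)=\bigl(\E(r+Z)_+^2\bigr)^{1/2},\qquad M=F',\qquad\psi=\Phi/F .
\]
For $\sigma<\sigma_c$, Lemma \ref{fix} below gives a unique $\rho>0$ with $F(\rho)+\gamma\psi(\rho)=1/\sigma$. Put
\[
q=1/M(\rho),\qquad\kappa=\sigma\rho q,\qquad u=\sigma F(\rho),\qquad a=\sigma\psi(\rho).
\]
The same lemma shows that the sequence
\begin{equation}\label{amp}
m^0=q,\qquad m^{k+1}=(\kappa+\sigma Sm^k)_+/u
\end{equation}
has a limit $x^*$ in $H$. Our second result compares the two iterations.

\begin{theorem}\label{thm2}
Let $\sigma<\sigma_c$. There is a constant $C$ such that, for every $T$ and all $h\le h(T)$,
\[
\int_0^T\|x(t)-x^*\|^2dt\le C .
\]
\end{theorem}

The next theorem is our main result. In it, time tends to infinity at fixed $n$.

\begin{theorem}\label{thm3}
Let $\gamma\in[-1,1]$ and $\sigma<\sigma_c$. There is a constant $C$, independent of $n$, such that w.h.p.\ the solution of \eqref{rep} converges to an equilibrium $\bx^\infty$ as $t\to\infty$, and
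\begin{equation}\label{main}
\int_0^\infty\|\bx(t)-\bx^\infty\|^2dt\le C .
\end{equation}
As $n\to\infty$, in probability, the empirical law of $\bx^\infty$ converges in $W_2$ to that of $(\rho+Z)_+/\E(\rho+Z)_+$, the fraction of positive entries of $\bx^\infty$ tends to $\Phi(\rho)$, and $\la\bx^\infty,Q\bx^\infty\ra\to\kappa$.
\end{theorem}

By \eqref{mass}, $\bar N$ then has a positive limit if $\mu+\la\bx^\infty,Q\bx^\infty\ra>0$, and grows exponentially if this number is negative. The time of \eqref{LV} is recovered by integrating $1/\bar N$. This locates the boundary of the phase of unbounded growth.

\begin{corollary}
Let $\sigma<\sigma_c$ and let $N(0)$ be a positive multiple of $\bx(0)$. If $\mu>-\kappa$, in particular if $\mu\ge0$, then w.h.p.\ the solution of \eqref{LV} converges to $\bx^\infty/(\mu+\la\bx^\infty,Q\bx^\infty\ra)$. If $\mu<-\kappa$, then w.h.p.\ it blows up in finite time.
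\end{corollary}

Finally, the threshold cannot be improved.

\begin{theorem}\label{thm4}
Let $|\gamma|<1$ and $\sigma>\sigma_c$. There are $c>0$ and pairs $T\le T'$, with $T$ arbitrarily large, such that w.h.p.
\[
\frac1{TT'}\int_0^T\!\!\int_0^{T'}\|\bx(t)-\bx(t')\|^2dt'dt\ge c .
\]
In particular, for every $C$, w.h.p.\ no vector $\bx^\infty$ satisfies \eqref{main}.
\end{theorem}

\begin{remark}
Unlike \cite{CEN}, we do not treat initial states chosen as a function of $A$. Theorem \ref{thm4} concerns times that do not grow with $n$. We make no claim for $\sigma=\sigma_c$, or for $\gamma=1$ and $\sigma>\sigma_c$.
\end{remark}

Here is an outline of the proofs. Theorem \ref{thm2} is the most delicate. For $\gamma\le0$, one Gaussian inequality shows that Volterra's function decreases in $H$, even where it fails to do so in $\R^n$. For $\gamma>0$ that inequality is not enough. We use instead that the Onsager term is a positive combination of past states. This gives a recursive inequality for the overlap of $x(t)$ with $x^*$, which plays the role of the overlap recursion in \cite{CT}. It closes once we prove that the memory fades. To reach infinite times in Theorem \ref{thm3}, we show that the abundant species respond passively to any small set of other species, and use a frequency-domain argument from control theory \cite{MR}. Theorem \ref{thm4} follows from the absence of equilibria in $H$, which is a failure of endogeny in the sense of \cite{AB}.

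Section \ref{s3} proves Theorem \ref{thm3} from Theorems \ref{thm1} and \ref{thm2}. Section \ref{s4} contains estimates for the cavity iteration. Sections \ref{s5}, \ref{s6} and \ref{s7} prove Theorems \ref{thm1}, \ref{thm2} and \ref{thm4}.

\section{Proof of Theorem \ref{thm3}}\label{s3}

We begin with two lemmas that are used throughout the paper.

\begin{lemma}\label{fix}
The function $M$ is increasing, is concave on $[0,\infty)$, and satisfies $M<1$ and $M(0)=1/\sqrt\pi$. The function $F+\gamma\psi$ increases strictly on $[0,\infty)$, from $1/\sigma_c$ to $\infty$. If $\sigma<\sigma_c$, then with $b=u-a$ and $s=\sigma\sqrt{\Phi(\rho)}=\sqrt{au}$,
\begin{equation}\label{par}
u=1-\gamma a,\qquad b=1-(1+\gamma)a=\sigma\rho M(\rho)>0,\qquad s<u,\qquad(1+\gamma)s<1 .
\end{equation}
Moreover $\|m^k\|=q$ and $m^k$ converges. Its limit $x^*$ and $z=\kappa+\sigma Sx^*$ satisfy
\begin{equation}\label{star}
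ux^*=z_+,\qquad\E x^*=1,\qquad\sigma S^*x^*=ax^*,\qquad\cQ x^*=\kappa+z_- .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $F^2$ three times gives $FM=\E(r+Z)_+$, $M^2+FM'=\Phi$ and $3MM'+FM''=\varphi$. By the Cauchy--Schwarz inequality $M^2<\Phi$, so $M<1$ and $M'>0$. The function $J=-FM''=3MM'-\varphi$ satisfies
\[
J(0)=(2-6/\pi)\varphi(0)>0,\qquad(F^3J)'=F^3(3M'^2+r\varphi).
\]
Hence $M''<0$ on $[0,\infty)$. Since $\psi=F-rM$, we get $(F+\gamma\psi)'=M-\gamma rM'\ge M(0)$ there. The relations \eqref{par} follow, the last one from $1-(1+\gamma)s=(\sqrt u-\sqrt a)(\sqrt u-\gamma\sqrt a)$.

The map in \eqref{amp} preserves the sphere of radius $q$. For jointly Gaussian standard variables $Z,Z'$, the Hermite expansion gives $\E(f(Z)-f(Z'))^2\le\E f'(Z)^2\,\E(Z-Z')^2$. So the map contracts distances on this sphere by the factor $s/u$. Gaussian integration by parts gives $\sigma S^*m^{k+1}=am^k$, and \eqref{star} follows.
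\end{proof}

Since $\rho>0$, we also have, for $Z,Z'$ as above,
\begin{equation}\label{half}
\E Z'^21_{\{\rho+Z>0\}}=\Phi(\rho)-(\E ZZ')^2\rho\varphi(\rho)\le\Phi(\rho).
\end{equation}

The second lemma is Bolthausen's conditioning argument \cite{Bol}, whose elliptic form is in \cite{GHN}. We need an exponential rate that does not depend on the number of steps. An \emph{exploration} of length $k$ is a list of vectors $v^1,\dots,v^k\in\R^n$ in which $v^j$ is a measurable function of $Av^1,\dots,Av^{j-1}$. Let $e_1,\dots,e_k$ be their Gram--Schmidt orthonormalization, where a new direction is chosen measurably in case of degeneracy, and let $\mathcal V$ be its span.

\begin{lemma}\label{cond}
On an enlarged probability space there are standard Gaussian vectors $g_1,\dots,g_k$ with the following properties. The vector $g_j$ is independent of $(g_i,Ae_i)_{i<j}$, and its construction involves only the first $j$ steps. Define $S_n:\mathcal V\to\R^n$ by $S_ne_j=g_j$. For each $\eps>0$ there is $c>0$, independent of $k$, such that for $n\ge n_0(\eps,k)$, with probability at least $1-e^{-cn}$, all unit vectors $v,w\in\mathcal V$ satisfy:
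\begin{itemize}
\item[\rm(a)] $\|Av-\sigma(S_n+\gamma S_n^*)v\|\le\eps$;
\item[\rm(b)] the empirical law of $(S_nv,S_nw)$ is within $\eps$, in $W_2$, of the law of a standard Gaussian pair with correlation $\la v,w\ra$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\hat e_j=e_j/\sqrt n$, and let $P_j$ be the projection onto $\{e_1,\dots,e_j\}^\perp$. By orthogonal invariance and induction, given $(W\hat e_i,W^T\hat e_i)_{i<j}$, the matrix $P_{j-1}WP_{j-1}$ has the same type of law as $W$ on the range of $P_{j-1}$. Adding independent Gaussian components, we can therefore write
\[
P_jW\hat e_j=P_jg_j,\qquad P_jW^T\hat e_j=P_j\bigl(\gamma g_j+\sqrt{1-\gamma^2}\,g_j'\bigr),\qquad\hat e_j\cdot W\hat e_j=d_j .
\]
Here $g_j,g_j'$ are standard Gaussian vectors, $d_j\sim N(0,1+\gamma)$, and these are independent of each other and of the past. It follows that
\[
\Bigl(\frac A\sigma-S_n-\gamma S_n^*\Bigr)e_j
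=d_j\hat e_j-\sum_{i\le j}(g_j\cdot\hat e_i)\hat e_i-\gamma\sum_{i\ge j}(g_i\cdot\hat e_j)\hat e_i+\sqrt{1-\gamma^2}\sum_{i<j}(g_i'\cdot\hat e_j)\hat e_i .
\]
Each of the arrays $(d_j)$, $(g_j\cdot\hat e_i)_{i\le j}$ and $(g_i'\cdot\hat e_j)_{i<j}$ consists of independent centered Gaussian variables of variance at most $2$. For the last array, this holds because $e_j$ depends on the vectors $g_i'$ only through $(g_i'\cdot\hat e_l)_{i<l<j}$. As $\|\hat e_i\|=n^{-1/2}$, a chi-square tail bound gives (a).

For a fixed orthonormal pair of coefficient vectors, the distance in (b) has mean $o(1)$ and is an $n^{-1/2}$-Lipschitz function of $(g_j)$. Gaussian concentration, a finite net and the bound $\|S_n\|\le2$, which fails with exponentially small probability, give (b) for all orthonormal pairs. Every other pair is a bounded linear image of an orthonormal one.
\end{proof}

\subsection{Two crucial propositions}

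Let $\sigma<\sigma_c$ and fix $k\ge1$. Since $\sigma Sm^j=\cA m^j-\gamma am^{j-1}$, with $m^{-1}=0$, the $m^j$ are outputs, and the vectors $\bmm^j$ are AMP iterates. Set
\[
\bz=\kappa+A\bmm^k-\gamma a\bmm^{k-1},\qquad\bw=\bz_+/u=\bmm^{k+1},\qquad\br=\kappa+\bz_--Q\bw .
\]
By Theorem \ref{thm1}(i) and \eqref{star}, the empirical law of $\bz$ converges to that of $\sigma q(\rho+Z)$, and w.h.p.\ $\|\br\|\le o_k(1)$, a number that tends to $0$ as $k\to\infty$. By induction $m^j\in H_j\setminus H_{j-1}$, so the queries $m^j$ are linearly independent. Hence $\|\bz-\kappa-\sigma S_n\bmm^k\|\to0$ in probability, by Section \ref{s51}.

For $\delta_1\in(0,1)$, let $B_0=\{i:\delta_1\le\bw_i\le1/\delta_1\}$ and $O_0=\{i:\bz_i\le-\delta_1\}$. We write $v_E$ for $1_Ev$, and extend the inner product to $\CC^n$.

\begin{proposition}[Passivity]\label{pass}
There are $\delta,c,K>0$, depending only on $\sigma$ and $\gamma$, such that for all $\delta_1$ and $k$ the following holds w.h.p. If $|E|\le\delta n$, $B=B_0\setminus E$, $\re\zeta\ge0$, and $v\in\CC^n$ is supported on $B\cup E$, then
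\begin{equation}\label{P}
c\|v\|^2\le\re\la v_E,Qv\ra+K\|(Qv)_B+\zeta v_B/\bw\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Consider an exploration of fixed length that begins with $\bmm^0,\dots,\bmm^k$. Let $v\in\mathcal V$ be a unit vector supported on a set $U=\{\bz>0\}\cup E$ with $|E|\le\delta n$. By Lemma \ref{cond}(a), $\la v,Av\ra\le(1+\gamma)\sigma\|1_US_nv\|+\eps$. By Lemma \ref{cond}(b) and \eqref{half}, $\|1_US_nv\|$ is at most $\sqrt{\Phi(\rho)}$ plus an error that vanishes with $\eps$ and $\delta$. Recall that $(1+\gamma)s<1$. So there are $c_0,c_1>0$, depending only on $\sigma$ and $\gamma$, such that for all small $\delta$,
\begin{equation}\label{coer}
\la v,Qv\ra\ge c_0\|v\|^2\quad\text{for all such }v .
\end{equation}
This holds outside an event of probability $e^{-c_1n}$, and an event of probability $o(1)$ that is common to all these explorations.

Put $\tau=c_0/L^2$, $\vartheta=(1-c_0^2/L^2)^{1/2}$ and $\eta=c_0^2/(32L^2)$. On $\CC^{B\cup E}$ define
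\[
J=D_\zeta1_B(I-\tau Q),\qquad D_\zeta=\operatorname{diag}\bigl((1+\tau\zeta/\bw)^{-1}\bigr).
\]
Continue the exploration with the real and imaginary parts of $f,Jf,\dots,J^\ell f$, where $\ell$ is a large constant. We do this for all sets $E,E'$ of size at most $\delta n$, all $f$ in an $\eta$-net of the unit sphere of $\CC^{E'}$, and all $\zeta$ in a fixed finite set; only the cases $E'\subset B\cup E$ matter. If $\delta$ is small, there are $O(e^{c_1n/2})$ choices. So w.h.p.\ \eqref{coer} holds for all of them.

By \eqref{coer}, $\|J^jf\|\le\vartheta^j$ for $j\le\ell$. Splitting $B\cup E$ into at most $2/\delta$ sets $E'$, we get $\|J^j\|\le2\sqrt{2/\delta}\,\vartheta^j$. Thus, for large $\ell$, $\|(I-J)^{-1}\|\le C$, where $C$ depends only on $\delta$ and $\vartheta$.

Now take $E'=E$, $f$ in the net, and $v=(I-J)^{-1}f$. Then $v_E=f$ and $(Qv)_B=-\zeta v_B/\bw$. Also $\|v\|\ge1$, and $v$ is within $C\vartheta^\ell$ of $\sum_{j<\ell}J^jf$. For large $\ell$, \eqref{coer} gives
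\[
\re\la f,Qv\ra\ge\re\la v,Qv\ra\ge\tfrac12c_0\|v\|^2 .
\]
Hence $\|v\|\le2L/c_0$, and the operator $\Sigma=1_EQ(I-J)^{-1}$ on $\CC^E$ has norm at most $4L^2/c_0$. By the choice of $\eta$, $\re\la f,\Sigma f\ra\ge c_0\|f\|^2/4$ for all $f\in\CC^E$.

The functions $w\mapsto(1+\tau\zeta/w)^{-1}$ on $[\delta_1,1/\delta_1]$, for $\re\zeta\ge0$, form a totally bounded family in the supremum norm. With a suitable finite set of $\zeta$, we therefore have $\|(I-J)^{-1}\|\le2C$ and $\re\la f,\Sigma f\ra\ge c_0\|f\|^2/8$ for all $\re\zeta\ge0$. Finally, any $v\in\CC^{B\cup E}$ satisfies
\[
(I-J)v=v_E+\tau D_\zeta p,\qquad p=(Qv)_B+\zeta v_B/\bw .
\]
So $\|v\|\le C'(\|v_E\|+\|p\|)$ and $\re\la v_E,Qv\ra\ge c_0\|v_E\|^2/16-C'\|p\|^2$. These imply \eqref{P}.
\end{proof}

From now on, fix $\delta_1$ so small that w.h.p.\ at most $\delta n/2$ indices lie outside $B_0\cup O_0$. This choice does not depend on $k$.

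\begin{proposition}[Trapping]\label{trap}
There are $\eps_0,C>0$ such that for all large $k$ the following holds w.h.p. There is $\bx^\circ\ge0$ with
\[
\bz^\circ:=Q\bx^\circ-\kappa\ge0,\qquad\bx^\circ\bz^\circ=0,\qquad\|\bx^\circ-\bw\|+\|\bz^\circ-\bz_-\|\le C\|\br\| .
\]
Let $V(\by)=\la1,\by-\bx^\circ+\bx^\circ\log(\bx^\circ/\by)\ra$. Every positive solution of $\dot\by=\by(\kappa-Q\by)$ with $V_0:=V(\by(0))\le\eps_0$ is global, converges to $\bx^\circ$, and satisfies
\[
\sup_tV(\by(t))+\int_0^\infty\|\by-\bx^\circ\|^2\le CV_0 .
\]
\end{proposition}

\begin{proof}
Let $\omega=\bw$ on $B_0$ and $\omega=1$ elsewhere. For a small constant $\eps'$, let $\mathcal K=\{\bw+d\ge0:\la d,d/\omega\ra\le\eps'\}$. By Brouwer's theorem, some $\bx^\circ=\bw+d\in\mathcal K$ minimizes the linear form $\la Q\bx^\circ-\kappa,\cdot\ra$ over $\mathcal K$. So there is a Lagrange multiplier $\zeta\ge0$, which vanishes unless $\la d,d/\omega\ra=\eps'$, such that
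\[
z':=Q\bx^\circ-\kappa+\zeta d/\omega=\bz_-+Qd-\br+\zeta d/\omega
\]
satisfies $z'\ge0$ and $z'\bx^\circ=0$. Let $B=B_0\cap\{\bx^\circ>0\}$ and $O=O_0\cap\{\bx^\circ=0\}$, and let $E$ be the remaining indices. We have $|d|\ge\delta_1$ on $B_0\setminus B$, and $|Qd-\br|\ge\delta_1$ on $O_0\setminus O$. Hence $|E|\le\delta n$ if $\eps'$ is small and $k$ is large. Now $d_O=0$ and $(Qd)_B+\zeta d_B/\bw=\br_B$. Complementarity gives $d(z'-\bz_-)\le0$, so $\la d_E,Qd\ra\le\la d_E,\br\ra$. By \eqref{P}, $\|d\|\le C\|\br\|$. For large $k$ this forces $\zeta=0$, which proves the first assertion.

Let $v=\by-\bx^\circ$ and $I(T)=\int_0^T\|v\|^2$. Let $V^i\ge0$ be the $i$th summand of $V(\by)$. Then
\begin{equation}\label{site}
\dot V^i=-v_i(Qv)_i-\bz^\circ_i\by_i\le(Av)_i^2 ,
\end{equation}
so the average of $\sup_{t\le T}V^i$ over $i$ is at most $V_0+L^2I(T)$. Fix a small $\eps_1\le\delta_1/4$, and suppose that $V_0+I(T)\le\eps_2$. Redefine $B\subset B_0$ and $O\subset O_0$ as the sets of indices at which
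\[
|\bx^\circ-\bw|+|\bz^\circ-\bz_-|\le\eps_1\qquad\text{and}\qquad\sup_{t\le T}|v|\le\eps_1,
\]
and let $E$ be the remaining indices. By Markov's inequality, $|E|\le\delta n$ if $\eps_2$ is small and $k$ is large, depending on $\eps_1$. The constants $C$ below do not depend on $\eps_1$.

On $O$ we have $\bx^\circ=0$, $\bz^\circ\ge\delta_1/2$ and $\by\le\eps_1$. Therefore
\[
\frac d{dt}\la1,\by_O\ra\le-\frac{\delta_1}{2\eps_1}\|\by_O\|^2+L\|\by_O\|\|v\| .
\]
On $B$ we have $\bz^\circ=0$ and $|\bw\log(\by/\bx^\circ)-v|\le C\eps_1|v|$. Define $\tilde v$ to be $\bw\log(\by/\bx^\circ)$ on $B$, $v$ on $E$, and $0$ on $O$. Then
\begin{equation}\label{tv}
\int_0^T\|\tilde v-v\|^2\le C\eps_1\bigl(V_0+I(T)\bigr),\qquad(Q\tilde v)_B+\dot{\tilde v}_B/\bw=\bigl(Q(\tilde v-v)\bigr)_B .
\end{equation}
Extend $\tilde v$ to $t<0$ by $e^t\tilde v_B(0)$. For $t>T$, let it be supported on $B$ and solve $\dot{\tilde v}_B=-\bw(Q\tilde v)_B$, continuously at $T$. This solution decays exponentially, because \eqref{P} with $v_E=0$ excludes eigenvalues with nonnegative real part. Apply \eqref{P}, with imaginary $\zeta$, to the Fourier transform of $\tilde v$. By Plancherel's theorem,
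\[
c\int_0^T\|\tilde v\|^2\le\int_0^T\la v_E,Q\tilde v\ra+C\int_0^T\|\tilde v-v\|^2+C\|v_B(0)\|^2 .
\]
Here $\|v_B(0)\|^2\le CV_0$, and $\int_0^T\la v_E,Qv\ra\le V_0$ by \eqref{site}. With \eqref{tv}, this yields $I(T)\le CV_0+C\sqrt{\eps_1}\,I(T)$. Choosing $\eps_1$ small, we find that $V_0+I(T)\le\eps_2$ implies $I(T)\le CV_0$.

If $\eps_0$ is small, continuity in $T$ gives $I(T)\le CV_0$ as long as the solution exists. By \eqref{site}, $V(\by)\le CV_0$ as well. So for fixed $n$ the solution is global and bounded, with bounded derivative. Since $I(\infty)<\infty$, it converges to $\bx^\circ$.
\end{proof}

\subsection{Establishing Theorem \ref{thm3}}

Let $v=\bx-\bx^\circ$. By Theorems \ref{thm1} and \ref{thm2} and Proposition \ref{trap}, there is $C$ such that, for every $T$ and all $k\ge k(T)$, w.h.p.\ $\int_0^T\|v\|^2\le C$. Hence some $t_0\in[1,T]$ satisfies $t_0\|v(t_0)\|^2\le C/\log T$.

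We have $\la\bx^\circ,Q\bx^\circ\ra=\kappa\la1,\bx^\circ\ra$ and $|\la1,\bx^\circ\ra-1|\le\|v\|$, so $|\la\bx,Q\bx\ra-\kappa|\le C(\|v\|+\|v\|^2)$. On $\{\bx^\circ>0\}$, the derivative of $\log\bx$ is $\la\bx,Q\bx\ra-\kappa-Qv$. Thus $\|1_{\{\bx^\circ>0\}}\log\bx(t_0)\|\le C\sqrt{t_0}$. On this set, the summand of $V(\bx)$ is
\[
v+(\bx^\circ\log\bx^\circ-\bx\log\bx)+v\log\bx\le C|v|^{1/2}+C|v|\bigl(1+\bx+\bx^\circ+|\log\bx|\bigr),
\]
and elsewhere it is $v$. It follows that $V(\bx(t_0))\le C(\log T)^{-1/4}$.

Fix a large $T$, and apply Proposition \ref{trap} with $\by(0)=\bx(t_0)$. Since $V(\by)$ stays small, $\la1,\by\ra$ stays in $[1/2,2]$. In the time $\int\la1,\by\ra$, the vector $\by/\la1,\by\ra$ is $\bx(t_0+\cdot)$. This proves convergence to $\bx^\infty=\bx^\circ/\la1,\bx^\circ\ra$. It also proves \eqref{main}, because $\|\bx^\infty-\bx^\circ\|\le o_k(1)$.

The limit $\bx^\infty$ does not depend on $k$. For every large $k$, w.h.p., it is within $o_k(1)$ of $\bw$. Its support is $\{\bx^\circ-\bz^\circ>0\}$, and $\bx^\circ-\bz^\circ$ is within $o_k(1)$ of $\bz_+/u-\bz_-$, whose limiting law has no atom. Also $\la\bx^\infty,Q\bx^\infty\ra=\kappa/\la1,\bx^\circ\ra$. Letting $k\to\infty$ gives the remaining assertions. \qed

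\section{Moment controls}\label{s4}

Here $\sigma$ and $\gamma$ are arbitrary. By \eqref{scheme},
\begin{equation}\label{int}
X(t)=\log\Bigl(1+\int_0^tx_0e^{\lambda(r)+\cA X(\underline r)}dr\Bigr).
\end{equation}
For a function $f$ of time, define the random function
\[
(\pi f)(t)=\int_0^tx(r)e^{X(r)-X(t)}f(\underline r)\,dr .
\]
The operator $\pi$ is positive, $\pi1\le1$, and
\begin{equation}\label{dpi}
(\pi f)'(t)=x(t)\bigl(f(\underline t)-\pi f(t)\bigr).
\end{equation}
Define a random operator $G$ and a deterministic operator $\nu$ by
\begin{equation}\label{dyson}
G=\pi+\gamma\pi\nu G,\qquad\nu=\sigma^2\E G .
\end{equation}
The value $\pi f(t)$ involves $f$ only at grid points strictly before $t$. So \eqref{dyson} determines $G$ and $\nu$ recursively, they have the same property, and all Neumann series below are finite sums. The weights that these operators give to the grid points are continuous and piecewise $C^1$ in $t$. We write $|\nu|$ for the operator whose weights are the absolute values of those of $\nu$.

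\begin{proposition}\label{resp}
We have $\sigma S^*X(t)=(\nu X)(t)$. If $\Lambda\ge8\sigma^2$ and $e_\Lambda(t)=e^{\Lambda t}$, then
\begin{equation}\label{nub}
|\nu|e_\Lambda\le(2\sigma^2/\Lambda)e_\Lambda .
\end{equation}
If $\gamma\ge0$, then $G$ and $\nu$ are positive, and there is a deterministic kernel $K\ge0$ such that
\begin{equation}\label{ker}
\sigma S^*x(t)=\int_0^tK(t,r)x(r)\,dr,\qquad(\nu f)'(t)=\int_0^tK(t,r)f'(r)\,dr
\end{equation}
for every absolutely continuous $f$ with $f(0)=0$.
\end{proposition}

\begin{proof}
Suppose that the first identity holds at all grid points before $t$. Substitute $\cA X=\sigma SX+\gamma\nu X$ in \eqref{int}. With the numbers $\lambda$ and $\nu$ held fixed, this expresses $X(t)$ as a smooth Lipschitz function of $\log x_0$ and the Gaussian variables $\sigma SX(jh)$. By the chain rule, its gradient in the latter solves the first equation of \eqref{dyson}. Gaussian integration by parts then gives the identity at $t$.

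Let $\beta(T)=\sup_{t\le T}|\nu|e_\Lambda/e_\Lambda$, which is continuous and vanishes at $0$. Since $\E x=1$, we have $\E\pi e_\Lambda\le e_\Lambda/\Lambda$. Also $\pi e_\Lambda\le e_\Lambda$. From $G=\pi\sum_j(\gamma\nu\pi)^j$, we get $\beta(1-\beta)\le\sigma^2/\Lambda\le1/8$ as long as $\beta<1$. By continuity $\beta<1/2$ for all $T$, and \eqref{nub} follows.

By \eqref{dpi}, $\pi$ preserves the cone of nonnegative nondecreasing functions. If $\gamma\ge0$, induction over the grid in \eqref{dyson} shows that $G$ and $\nu$ are positive and preserve this cone. Hence $K(t,r)=(\nu1_{(r,\infty)})'(t)$ is nonnegative. It satisfies \eqref{ker}.
\end{proof}

We also need a version of $x$ without jumps. Let $\tilde x(t)=x_0e^{-\cQ X(t)}/\E\bigl[x_0e^{-\cQ X(t)}\bigr]$, so that
\begin{equation}\label{g}
g:=\partial_t\log\tilde x=\la\tilde x,\cQ x\ra-\cQ x .
\end{equation}

\begin{proposition}\label{mom}
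For each $T$ there is $C$, independent of $h$, such that for $t\le T$ and $p\ge2$,
\[
\|\log x(t)\|_p+\|\cA x(t)\|_p\le C\sqrt p,\qquad\|\log\tilde x(t)-\log x(t)\|_p\le Ch\sqrt p .
\]
In particular, each moment of $x(t)$ and $\tilde x(t)$ is bounded uniformly, and $\|\tilde x(t)-x(t)\|_4\le Ch$.
\end{proposition}

\begin{proof}
Since $X$ is nonnegative and nondecreasing, $\|X(t)-X(r)\|^2\le\|X(t)\|^2-\|X(r)\|^2$ for $r\le t$. Compare $SX$ with a Brownian motion by the Sudakov--Fernique inequality. With Gaussian concentration, this shows that $Y=\max_{jh\le T}|SX(jh)|$ satisfies $\|Y\|_p\le C\sqrt p\,\|X(T)\|$. Jensen's inequality gives $\E\log x\le0$, so $\lambda\le C(1+\|X(T)\|)$. By \eqref{int} and \eqref{nub} with $\Lambda=8\sigma^2$,
\[
\sup_{t\le T}X/e_\Lambda\le C\bigl(1+\|X(T)\|+Y\bigr)+\tfrac14\sup_{t\le T}X/e_\Lambda .
\]
Hence $\|X(T)\|_p\le C\sqrt p\,(1+\|X(T)\|)$. As $\E X(T)=T$, H\"older's inequality gives $\|X(T)\|\le T^{1/3}\|X(T)\|_4^{2/3}$. Therefore $\|X(T)\|\le C$.

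It follows that $X(t)$ and $\cA X(\underline t)$ have $L^p$ norms at most $C\sqrt p$. Then $\E x=1$ gives $|\lambda|\le C$, and the bound on $\log x$ follows. In particular $\|x\|\le C$. By \eqref{dpi}--\eqref{nub}, $|(Gf)'(t)|\le Cx(t)\sup|f|$, and so $|(\nu f)'|\le C\sup|f|$. Thus $|\sigma S^*x(t)|=|(\nu X)'(t)|\le CX(T)$, which gives the bound on $\cA x$. Finally, $\log\tilde x-\log x=\Delta-\log\E[xe^\Delta]$, where $\Delta=\int_{\underline t}^t\cA x$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s5}

\subsection{Programs}\label{s51}

Assume first that the queries are linearly independent in $H$. We prove (i) by induction along the program, jointly with the convergence of $S_n\mathbf v$ to $Sv$ for every query $v$. Lipschitz maps preserve convergence in $W_2$, so only queries need attention.

At the $j$th query, the Gram--Schmidt coefficients converge. So $e_j$ converges jointly to the corresponding orthonormalized query $\bar e_j\in H$, which by induction is a function of $x_0,S\bar e_1,\dots,S\bar e_{j-1}$. Hence $S\bar e_j$ is a standard normal variable independent of all earlier entries. The vector $g_j$ is likewise independent of the past, and the law of large numbers applies. Moreover, $Sw$ is independent of $\bar e_j$ when $w\perp\bar e_1,\dots,\bar e_{j-1}$, so
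\[
S^*\bar e_j=\sum_{i<j}\la S\bar e_i,\bar e_j\ra\bar e_i,\qquad\text{while}\qquad S_n^*e_j=\sum_{i<j}\la g_i,e_j\ra e_i+o(1).
\]
Lemma \ref{cond}(a) completes the step.

If a query is a linear combination of earlier ones in $H$, then by induction the same relation holds in $\R^n$ up to $o(1)$. Replacing its answer by that combination of earlier answers changes all later vectors by $o(1)$. This proves (i).

\subsection{The differential equation}

We use the relative entropy method \cite{Daf}. Here constants may depend on $T$, but not on $h$ or on the level $K$ below. Truncate $g$ at a high level, and then sample it on a fine partition, at points off the grid. This gives a step function $\hat g$ whose values are bounded outputs. By Proposition \ref{mom}, $\exp\int_0^Tg_+$ has all moments. By dominated convergence, we can arrange that $y(t)=x_0\exp\int_0^t\hat g$ satisfies
\[
\|\hat g-g\|_4+\|y-\tilde x\|_4\le h\qquad\text{on }[0,T].
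\]
The variables $y(t)$ are bounded outputs. Both $y$ and $\by$ are Lipschitz in $t$ for the supremum norm, uniformly in $n$. It is therefore enough to prove (ii) for this $y$.

Let $K$ be large and $\epsilon=h+e^{-cK^2}$, with $c$ small. Write $\hat{\mathbf g}=\la\tilde x,\cQ x\ra-Q\by+r$. By (i), \eqref{g} and Proposition \ref{mom}, w.h.p.\ and uniformly on $[0,T]$,
\[
\|r\|+|\la1,\by\ra-1|+\|(\hat{\mathbf g}-K)_+\|_4\le C\epsilon,\qquad\|\by\|_4\le C .
\]
Put $d=\bx-\by$, $\eta=\by\log(\by/\bx)+d\ge0$ and $\mathcal H=\la1,\eta\ra$. Then $\partial_t\log(\bx/\by)=\beta-Qd-r$, where the scalar $\beta$ satisfies $|\beta|\le C(1+\|d\|^2)$. Direct differentiation gives
\[
\dot{\mathcal H}=\la\hat{\mathbf g},\eta\ra-\la d,Qd\ra+\beta\la1,d\ra-\la d,r\ra .
\]
The last two terms are at most $C\epsilon(1+\|d\|^2)$. Since $\|\log(\bx/\by)\|\le C(1+\int_0^t\|d\|^2)$, H\"older's inequality gives
\[
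\la\hat{\mathbf g},\eta\ra\le K\mathcal H+C\epsilon\Bigl(1+\|d\|+\int_0^t\|d\|^2\Bigr).
\]
By a union bound over principal submatrices, there is $\delta_0>0$ such that w.h.p.\ $\la v,Av\ra\le\|v\|^2/4$ for all $v$ with at most $\delta_0n$ nonzero entries. The set $\{\max(\bx,\by)>3/\delta_0\}$ has at most $\delta_0n$ elements. Outside it, $d^2\le2\max(\bx,\by)\eta\le C\eta$. Splitting $d$ accordingly, we obtain $\la d,Qd\ra\ge\|d\|^2/2-C\mathcal H$.

For small $\epsilon$, the function $U=\mathcal H+\frac14\int_0^t\|d\|^2$ thus satisfies $\dot U\le(K+C)U+C\epsilon$ and $U(0)=0$. Hence $U(T)\le Ce^{KT}(h+e^{-cK^2})$. Take $K$ large and then $h$ small. \qed

\section{Proof of Theorem \ref{thm2}}\label{s6}

Fix a large $T$. Take $h$ so small that the $O(h)$ errors from Proposition \ref{mom}, and their integrals over $[0,T]$, are at most $1$. In this section $t\le T$, and the constants $c,C>0$ depend on neither $T$ nor $h$. Put $v=x-x^*$ and
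\begin{equation}\label{D}
D=-\la v,\cQ x\ra=(1+\gamma)\sigma\la v,Sv\ra-\|v\|^2-\la z_-,x\ra ,
\end{equation}
where we used \eqref{star} and $\E v=0$. By \eqref{g}, Volterra's function $\la x^*,\log(x^*/\tilde x)\ra\ge0$ has derivative $D+O(h)$. Therefore
\begin{equation}\label{low}
\int_0^tD\ge-C .
\end{equation}

\subsection{The case $\gamma\le0$}

The function $r\mapsto\E(\kappa+\sqrt rZ)_+^2$ has the decreasing derivative $\Phi(\kappa/\sqrt r)$. So for $w\in H$,
\[
\E(z+\sigma Sw)_+^2\le u^2q^2+s^2\bigl(2\la x^*,w\ra+\|w\|^2\bigr)=u^2q^2+2u\sigma\la x^*,Sw\ra+s^2\|w\|^2 .
\]
Since $x\ge0$, we also have $2ux(z+\sigma Sw)\le u^2x^2+(z+\sigma Sw)_+^2$. Taking expectations gives
\[
2u\sigma\la v,Sw\ra\le u^2\|v\|^2+s^2\|w\|^2+2u\la z_-,x\ra .
\]
With $w=uv/s$, this reads $\sigma\la v,Sv\ra\le s\|v\|^2+(s/u)\la z_-,x\ra$. If $\gamma\le0$, then \eqref{par} and \eqref{D} give $D\le-c\|v\|^2$, and \eqref{low} proves the theorem.

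When $\gamma>0$, the factor $(1+\gamma)s/u$ exceeds $1$ near the threshold, and this argument fails. We assume $\gamma>0$ from now on.

\subsection{Step I: Overlap inequalities}

Let $P=\sigma S^*x$, and introduce the norms and overlaps
\[
\xi=\|x\|/q,\qquad\eta=\|P\|/q,\qquad R=\la x,x^*\ra/q^2,\qquad B=\la P,x^*\ra/q^2 .
\]
Then $0\le R\le\xi$, $\xi\ge1/q$, and $B\ge0$ by \eqref{ker}. Note also that $0<a<1$.

\begin{lemma}
The following inequalities hold:
\begin{align}
D/q^2&\le-c(\xi-1)^2-(1-a)(\xi-R)+\gamma(\eta-B),\label{I}\\
D/q^2&\le(1-a)R-\gamma B-\Bigl(\frac b{1+\gamma}+c\Bigr)\xi,\label{II}\\
D/q^2&\le\xi-c\xi^2 .\label{III}
\end{align}
\end{lemma}

\begin{proof}
Since $\sigma S^*x^*=ax^*$ and $\la x,\cA x\ra=(1+\gamma)\la x,P\ra$,
\begin{equation}\label{D2}
D/q^2\le(1+\gamma)\xi\eta-\xi^2+(1-a)R-\gamma B .
\end{equation}
Let $M_0=M(\rho)=1/q$ and $y=1/\xi-1$. Then $-1<y\le q-1<\sqrt\pi-1<1$. For a unit vector $w\in H$ and $r\in\R$, we have $r+\la S^*x,w\ra=\la x,r+Sw\ra\le\|x\|F(r)$. Thus
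\begin{equation}\label{gauss}
\eta/\xi\le\sigma\bigl(F(r)-rM_0(1+y)\bigr).
\end{equation}
The choice $r=0$ gives \eqref{III}, since $(1+\gamma)\sigma<\sqrt2$.

Next take $r=\rho(1+l)$ with $l=2y/(1-y)\ge-1$. By the concavity of $M$ on $[0,\infty)$, for either sign of $l$,
\[
\int_\rho^r(M-M_0)\le\frac{\rho l^2}2\bigl(M_0-M(0)\bigr)\le\vartheta\rho M_0\frac{y^2}{1-y},\qquad\vartheta=\frac{2M_0-2/\sqrt\pi}{2M_0-1}<1 .
\]
The second inequality uses $M_0(1-y)\ge2M_0-1$. The right side of \eqref{gauss} equals $a-by-bly+\sigma\int_\rho^r(M-M_0)$. Since $y/(1-\gamma y)\le y+y^2/(1-y)$, we obtain
\begin{equation}\label{key}
\frac\eta\xi\le a-by-(2-\vartheta)\frac{by^2}{1-y}\le a-\frac{by}{1-\gamma y}-cy^2 .
\end{equation}
Multiply by $\xi^2(1-\gamma y)\ge(2-\sqrt\pi)\xi^2$, and use $b+\gamma a=1-a$. The result is
\[
\bigl((1+\gamma)\xi-\gamma\bigr)\eta\le\xi(\xi-1+a)-c(\xi-1)^2 ,
\]
which gives \eqref{I} when inserted in \eqref{D2}. From \eqref{key} we also get
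\[
\xi-(1+\gamma)\eta\ge\frac b{1-\gamma y}+\frac{cy^2}{1+y}\ge\frac b{1+\gamma}+c' .
\]
The margin $c'>0$ comes from the first term if $y\ge-1/2$, and from the second otherwise. This gives \eqref{II}.
\end{proof}

\subsection{Step II: The memory fades}

In \eqref{I}, the term $\eta-B$ is controlled by the past values of $\xi-R$. We must rule out that $\nu$ keeps much of its weight on early times, when $x$ was far from $x^*$. The next lemma does so whenever the gain of $\gamma\nu$ is less than $1/2$.

\begin{lemma}\label{fade}
Let $0<\theta<\theta'<1/2$. There is $\eps\in(0,1)$, depending only on $\theta,\theta'$ and $\sigma$, with the following property. Let $f$ be continuous and nondecreasing on $[0,T]$, with $f(0)=0$ and $f>0$ elsewhere, and put $\chi=\max(1,f)^{-\eps}$. If $\gamma\nu f\le\theta f$, then $\gamma\nu(\chi f)\le\theta'\chi f$.
\end{lemma}

\begin{proof}
Write $\bar\nu=\gamma\nu$. For an operator $U$, let $U^\sharp=U\chi-\chi U$ be its commutator with multiplication by $\chi$. Since $\chi$ is nonincreasing, $\pi^\sharp$ and $\bar\nu^\sharp$ are positive operators. The inequality $r^{1-\eps}-r\le\eps$ on $[0,1]$ gives $(\chi(t')-\chi(t))f(t')\le\eps\chi(t)f(t)$ for $t'\le t$. Hence $\pi^\sharp f\le\eps\chi f$. Since $\pi f\le f$, the Neumann series for $G$ gives $Gf\le f/(1-\theta)$ and $(1+\bar\nu G)f\le2f$. Applying the Leibniz rule to \eqref{dyson} and solving for $G^\sharp$, we find
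\[
G^\sharp=(1+G\bar\nu)\pi^\sharp(1+\bar\nu G)+G\bar\nu^\sharp G .
\]
Let $\Delta=\Delta(t)$ be the least constant with $\bar\nu^\sharp f\le\Delta\chi f$ on $[0,t]$. It is continuous in $t$ and vanishes for small $t$. On $[0,t]$ we have $\bar\nu(\chi f)\le(\theta+\Delta)\chi f$ and
\[
G^\sharp f\le2\eps(1+G\bar\nu)(\chi f)+\frac\Delta{1-\theta}G(\chi f).
\]
Multiply by $\gamma\sigma^2$ and take expectations. Since $\gamma\sigma^2\E G=\bar\nu$, this yields
\[
\Delta\le2\eps\bigl(\sigma^2+(\theta+\Delta)^2\bigr)+\frac{\theta+\Delta}{1-\theta}\,\Delta .
\]
Because $\theta'<1-\theta$, the value $\Delta=\theta'-\theta$ violates this inequality when $\eps$ is small. By continuity, $\Delta(T)<\theta'-\theta$.
\end{proof}

\subsection{Step III: Convergence on average}

Let $\cR(t)=\int_0^tR$ and $\cE(t)=\int_0^t(\xi-R)$. By \eqref{ker} and the triangle inequality,
\begin{equation}\label{cone}
\int_0^tB=\nu\cR(t),\qquad\int_0^t(\eta-B)\le\nu\cE(t).
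\end{equation}
Integrating \eqref{II} and \eqref{III}, and using \eqref{low}, gives $ct-C\le\cR(t)\le C(1+t)$. Since $\xi\ge R$ and $1-a-b/(1+\gamma)=\gamma/(1+\gamma)$, it also gives
\[
\gamma\nu\cR\le\Bigl(\frac\gamma{1+\gamma}-c\Bigr)\cR+C .
\]
So there are constants $T_1\ge1$ and
\[
0<\theta<\theta'<\frac\gamma{1+\gamma}\le\min\Bigl(\frac12,1-a\Bigr)
\]
such that $\gamma\nu\cR\le\theta\cR$ on $[T_1,T]$. Put $f(t)=\cR(t)e^{-\Lambda(T_1-t)_+}$, with $\Lambda=8\sigma^2/\theta$. Then $\gamma\nu f\le\theta f$ on $[0,T]$. For $t\ge T_1$ this follows from $f\le\cR$. For $t\le T_1$ it follows from \eqref{nub}, since $\cR$ is nondecreasing.

On $[0,T_1]$, Proposition \ref{mom} gives $\xi\le C$ and, by Jensen's inequality, $q^2R\ge\exp\la x^*,\log x\ra\ge c$. Thus Lemma \ref{fade} applies to $f$. Moreover $\cE\le C\chi f$ on $[0,T_1]$, and $\chi f\ge c$ on $[T_1,T]$. Combining \eqref{low}, \eqref{I} and \eqref{cone}, we arrive at the overlap recursion
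\begin{equation}\label{rec}
c\int_0^t(\xi-1)^2+(1-a)\cE(t)\le C+\gamma\nu\cE(t).
\end{equation}
Let $C_1=\sup_{(0,T]}\cE/(\chi f)$. By \eqref{rec} and Lemma \ref{fade}, either $C_1\le C$ or $(1-a)C_1\le C+\theta'C_1$. As $\theta'<1-a$, $C_1$ is bounded in both cases. So the right side of \eqref{rec} is at most $C(1+t)^{1-\eps}$. Since $\|v\|^2/q^2=(\xi-1)^2+2(\xi-R)$,
\begin{equation}\label{avg}
\int_0^t\|v\|^2\le C(1+t)^{1-\eps}.
\end{equation}

\subsection{Step IV: Completion of the proof}

By \eqref{star} and \eqref{g}, $\|g+z_-\|\le C(\|v\|+\|v\|^2)+O(h)$. So \eqref{avg} gives
\[
\|\log x(t)+tz_-\|\le C(1+t)^{1-\eps/2}.
\]
Consider the event $E_t=\{z\le0,\ x(t)>1/(1+t)\}$. On it, either $|z|\le t^{-\eps/4}$ or $\log x(t)+tz_-\ge t^{1-\eps/4}-\log(1+t)$. Hence $\PP(E_t)\le Ct^{-\eps/4}$ for large $t$. Outside $\{z>0\}\cup E_t$ we have $|v|\le1/(1+t)$. Since $Sv$ and $z$ are jointly Gaussian, \eqref{half} yields
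\[
\sigma\la v,Sv\ra\le\bigl(s+C\PP(E_t)^{1/4}\bigr)\|v\|^2+\frac{\sigma\|v\|}{1+t}.
\]
By \eqref{par} and \eqref{D}, there is a constant $T_2$ such that $D\le-c\|v\|^2+C(1+t)^{-2}$ for $t\ge T_2$. On $[0,T_2]$, the integrals of $D$ and $\|v\|^2$ are at most $C$, by \eqref{avg}. Now \eqref{low} gives $\int_0^T\|v\|^2\le C$. \qed

\section{Proof of Theorem \ref{thm4}}\label{s7}

Let $|\gamma|<1$. We assume that the conclusion fails, and deduce that $\sigma\le\sigma_c$.

\subsection{Step I: An equilibrium in the cavity space}

By Theorem \ref{thm1}, cavity iterations with different small steps approximate the same path $\bx$. So as $h\to0$ they are Cauchy in $L^2([0,T];H)$, for each $T$. Let $\bar x$ be the limit. By \eqref{g}, for almost every $t$,
\[
\log\bar x(t)=\log x_0+\int_0^t\bigl(\la\bar x,\cQ\bar x\ra-\cQ\bar x\bigr).
\]
The double integral in Theorem \ref{thm4} converges in probability to its analogue for $\bar x$. By assumption, the latter tends to $0$ as $T,T'\to\infty$. Hence the time averages of $\bar x$ converge to some $x\in H$ with $x\ge0$ and $\E x=1$, and $T^{-1}\int_0^T\|\bar x-x\|^2\to0$. Note that $x$ is a limit of outputs.

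With $\kappa'=\la x,\cQ x\ra$, we get $t^{-1}\log\bar x(t)\to\kappa'-\cQ x$. Along a sequence of times, this holds almost surely, and also $\bar x(t)\to x$ almost surely. So $\kappa'-\cQ x\le0$, with equality on $\{x>0\}$. In other words,
\[
x=y_+,\qquad y=\kappa'+\sigma Sx+\gamma P,\qquad P=\sigma S^*x .
\]

We claim that $p=\PP(y=0)$ vanishes. Suppose that $p>0$, and let $\eps$ be small. Take an output $y'$ with $\|y'-y\|\le\eps^2$, and put $v=(\by'-\eps)_+$, $J=\{\by'>\eps\}$ and $J'=\{|\by'|\le\eps\}$. By Theorem \ref{thm1}(i), w.h.p.
\begin{equation}\label{atom}
|J'|\ge pn/2,\qquad v=v_J,\qquad1/2\le\|v\|\le C,\qquad\|(Qv-\kappa')_{J\cup J'}\|\le C\eps .
\end{equation}
For a fixed vector $v$, the covariance of $Av$ is at least $\sigma^2(1-|\gamma|)\|v\|^2I$. So for fixed $J,J'$ and $v$, the last condition has probability at most $C^n\eps^{|J|+|J'|}$. There are $3^n$ pairs of disjoint sets, and an $\eps$-net of the possible $v$ has at most $C^n\eps^{-|J|}$ points. Thus the probability that \eqref{atom} holds for some $J,J',v$ is at most $C^n\eps^{pn/2}+o(1)$. For small $\eps$ this is a contradiction.

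\subsection{Step II: The equilibrium has no memory}

For $k\ge-1$, let $v_{>k}$ be the projection of $v$ onto $H_k^\perp$. Then $(Sv)_{>k+1}=S(v_{>k})$, and so $P_{>k}=\sigma S^*(x_{>k+1})$. Put $s=\sigma\sqrt{\PP(y>0)}>0$. For any $u>0$, write
\begin{equation}\label{dec}
uy_+-y_-=y-(1-u)x=Y+r,\qquad r=\gamma P_{>k+1}-(1-u)x_{>k+1}.
\end{equation}
Here $Y$ is the sum of an $\cF_{k+1}$-measurable variable and the independent Gaussian variable $\sigma S(x_{>k})$. If $x_{>k+1}=0$ and $x_{>k}\ne0$, then $r=0$ and $ux=Y_+$ is not $\cF_{k+1}$-measurable, which is absurd. Hence $x_{>k}\ne0$ for all $k$.

Let $f=ux-Y_+$. Gaussian integration by parts gives
\begin{equation}\label{tail}
uP_{>k}-\sigma^2\PP(Y>0)\,x_{>k}=\sigma(S^*f)_{>k}.
\end{equation}
We have $|f|\le|r|$, and $f$ is supported on $U=\{y>0\}\cup\{Y>0\}$. Let $k\to\infty$, uniformly for $u$ in compact subsets of $(0,\infty)$. Then $\|r\|\to0$. Since $\PP(y=0)=0$, the events $\{Y>0\}$ and $\{y>0\}$ differ by an event of probability $o(1)$. So $U$ differs by probability $o(1)$ from an event in $\cF_{k+1}$. Therefore $\sigma\|1_USw\|\le s+o(1)$ for all unit vectors $w\perp H_k$, and the right side of \eqref{tail} has norm at most $(s+o(1))\|r\|$.

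Define $\zeta_k\in\CC$, with $\im\zeta_k\ge0$, by the requirement that $\|P_{>k}-\beta x_{>k}\|=|\zeta_k-\beta|\,\|x_{>k}\|$ for all real $\beta$. Then $|\zeta_k|\le\sigma$. Let $\omega_k=1-\gamma\zeta_k$. Since $\|x_{>k+1}\|\le\|x_{>k}\|$, we have shown that
\begin{equation}\label{mob}
\bigl|u\zeta_k-\sigma^2\PP(Y>0)\bigr|\le(s+o(1))\,|u-\omega_{k+1}|,\qquad\sigma^2\PP(Y>0)=s^2+o(1).
\end{equation}
Taking $u$ large gives $\limsup|\zeta_k|\le s$. Taking $u$ small gives $\liminf|\omega_k|\ge s$. Hence $2\re\omega_k=1+|\omega_k|^2-\gamma^2|\zeta_k|^2\ge1-o(1)$. We may therefore choose $u=|\omega_{k+1}|^2/\re\omega_{k+1}$, which stays in a compact subset of $(0,\infty)$. For this choice, $|u-\omega_{k+1}|/u=|\im\omega_{k+1}|/|\omega_{k+1}|$, and \eqref{mob} gives
\[
\im\zeta_k\le(|\gamma|+o(1))\im\zeta_{k+1}.
\]
Since $|\gamma|<1$ and $\zeta_k$ is bounded, $\im\zeta_k=0$ for all large $k$.

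\subsection{Step III: Completion of the proof}

By Step II, there is a real number $a$ with $P_{>k}=ax_{>k}$ for all large $k$, and $u=1-\gamma a\ge s$. Use this $u$ in \eqref{dec}. Whenever $P_{>k+1}=ax_{>k+1}$, we have $r=0$, and \eqref{tail} gives $uP_{>k}=s^2x_{>k}$. Projecting onto $H_{k+1}^\perp$ shows that $a=s^2/u$, so $P_{>k}=ax_{>k}$. Descending to $k=-1$, we find $P=ax$, and hence $ux=(\kappa'+\sigma Sx)_+$.

Let $\rho=\kappa'/(\sigma\|x\|)$. Then $u=\sigma F(\rho)$, $s^2=\sigma^2\Phi(\rho)$ and $a=\sigma\psi(\rho)$. The inequality $s\le u$, which is the de Almeida--Thouless condition of this model, says that $\rho M(\rho)=F(\rho)-\psi(\rho)\ge0$. Thus $\rho\ge0$, and Lemma \ref{fix} gives $1/\sigma=F(\rho)+\gamma\psi(\rho)\ge1/\sigma_c$. \qed

\end{document}
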